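\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\esp}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}

\title{Dirichlet process mixtures recover the unknown noise variance\\
in Gaussian deconvolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A signal with unknown distribution $G_0$ is observed through Gaussian noise of
unknown variance $v_0$. We study the usual Bayesian procedure, which puts a
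Dirichlet process prior with full support on the signal and an independent prior
on the variance. The model is not identifiable on the support of this prior,
since every variance below $v_0$ reproduces the law of the data exactly.

We prove that the posterior is nevertheless consistent for $(G_0,v_0)$ whenever
$G_0$ has no Gaussian component and satisfies a tail condition. Exponential tails
suffice if the base measure is a Student law, or a normal law with the usual
hyperprior. No condition is placed on the Fourier transform of $G_0$.

For bounded signals the same posterior attains the minimax rates,
$\log\log n/\log n$ for the variance and its square root for the signal
distribution, without knowing the bound. The proofs rest on upper and lower
bounds for the marginal likelihood in terms of a partition function of
non-colliding Brownian paths.

\medskip\noindent\textbf{R\'esum\'e.}
Nous \'etudions la d\'econvolution gaussienne \`a variance inconnue sous un a
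priori de Dirichlet de support plein. Malgr\'e le d\'efaut d'identifiabilit\'e,
la loi a posteriori est consistante si le signal n'a pas de composante gaussienne
et si ses queues sont assez l\'eg\`eres. Pour un signal born\'e, elle atteint les
vitesses minimax.
\end{abstract}

\section{Introduction}

\subsection*{Convolution model with unknown noise level}

We observe
\begin{equation}\label{model}
Y_j=X_j+\sqrt{v_0}\,Z_j,\qquad 1\le j\le n,
\end{equation}
where the $X_j$ have distribution $G_0$, the $Z_j$ are standard normal, and all
these variables are independent. Both $G_0$ and $v_0>0$ are \textbf{unknown}.
Let $\varphi_v$ be the density of $N(0,v)$ and put $f_{G,v}=G*\varphi_v$. The
observations have density $f_0=f_{G_0,v_0}$. With $G_t=G_0*N(0,t)$, we also have
\begin{equation}\label{ridge}
f_{G_t,\,v_0-t}=f_0\qquad\text{for all } 0<t<v_0 .
\end{equation}
The customary way to single out one pair is to require that the signal have
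\textbf{no Gaussian component}, meaning that it is not of the form $G'*N(0,s)$
with $s>0$.

The standard Bayesian procedure for \eqref{model} is the Dirichlet process
location mixture \cite{Fer,Lo,EW}. The signal distribution $G$ receives a
Dirichlet process prior whose base measure has a positive density on $\R$, and
$v$ receives, for instance, an inverse gamma prior. The whole curve \eqref{ridge}
lies in the support of this prior, and the likelihood is constant along it. We
ask whether the posterior distribution of $v$ nevertheless converges to $v_0$.
The answer decides whether the fitted mixing distribution, and the shrinkage rule
derived from it, describe the signal.

\subsection*{Frequentist and Bayesian procedures in this model}

Frequentist estimators of $v_0$ have been built for several identifiable classes
of signals. Finite mixtures are treated by moments in \cite{Lin,WY}. Conditions on
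the Laplace or Fourier transform of the signal are used in \cite{Mat,BM}, and
signals which avoid a set of positive measure are considered in \cite{SVB}. For
bounded signals, Kotekal \cite{Kot} proved that the minimax rate for $v_0$ is
$\log\log n/\log n$ in absolute error.

On the Bayesian side, the density $f_0$ is recovered at a nearly parametric rate
\cite{GvdV}. When the noise is known, rates for $G$ follow from inversion
inequalities, which bound a distance between mixing distributions by a distance
between mixture densities \cite{Ngu,RS}. The case of an unknown noise scale is
mentioned in \cite{RS} and left aside. The closest work to ours is that of
Bariletto, Le, Rinaldo and Ho \cite{BLRH}. They prove inversion inequalities with
an unknown common scale, for several kernels and in any dimension. For the
Gaussian kernel these give, in general, logarithmic posterior rates for the scale
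and doubly logarithmic rates for the mixing distribution.

An inversion inequality can only hold on a parameter set where the model is
identifiable, for example when the locations are confined to a known bounded set.
By \eqref{ridge}, none holds for a prior with full support, and no test separates
$v_0$ from a smaller variance. To our knowledge, consistency for such a prior was
open even when $G_0$ is uniform on an interval.

\medskip
Our first goal is to prove consistency for every signal without Gaussian
component, subject only to a tail condition. The reason is that the pairs $(G,v)$
which fit the data have far less prior mass when $v$ is too small. An effect of
this kind is known for overfitted finite mixtures \cite{RM}. Comparisons of prior
masses also underlie the lower bounds of \cite{Cas}, and upper bounds for the
marginal likelihood of a Dirichlet mixture at a finite mixture are given in
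\cite{HRR}. In our problem, the logarithms of the two masses to be compared may
have the same order, and that order depends on $G_0$. Bounds with unspecified
constants in the exponent are therefore not enough. We express both masses through
one functional of $G_0$, and show that this functional is strictly monotone.

Our second goal is to obtain rates. For bounded signals, the unmodified posterior
attains the rate of \cite{Kot} for $v_0$ and the minimax rate for $G_0$.

\subsection*{Notation, definitions, assumptions}

We write $\lambda=\log n$ throughout. Probability and expectation under
\eqref{model} are denoted by $\pr_0$ and $\esp_0$. The distribution functions of
$f_{G,v}$ and $f_0$ are $F_{G,v}$ and $F_0$, and $\Phi_G$ is the characteristic
function of $G$. Weak convergence is metrized by
\[
d(G,G')=\sup\Big\{\int\psi\,d(G-G'):\ |\psi|\le1,\ \psi \text{ is 1-Lipschitz}\Big\}.
\]

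Under the prior $\Pi$, the distribution $G$ is a Dirichlet process with base
measure $\alpha h(\theta)\,d\theta$, where $\alpha>0$ is fixed and $h$ is a
probability density. The density $h$ may itself be random, so that hyperpriors are
covered. The posterior is denoted by $\Pi_n$.

\medskip\noindent
\textbf{Assumption (V)} The variance $v$ is independent of $(h,G)$. It has a
density which is bounded away from zero on compact subsets of $(0,\infty)$.

\medskip\noindent
\textbf{Assumption (H)} For some $C_h$ and all $k\ge1$, we have
$\esp\|h\|_\infty^k\le(C_hk)^{C_hk}$. Moreover, for some function
$\kappa:[1,\infty)\to[1,\infty)$,
\[
\Pi\Big(\inf_{|\theta|\le R+2}h(\theta)\ge e^{-\kappa(R)}\Big)\ge e^{-\kappa(R)},
\qquad R\ge1 .
\]

Both assumptions are in force in the whole paper. Given $R_n\ge1$, we put
\[
N_n=(R_n+\sqrt\lambda)\sqrt\lambda,\qquad
E_n=N_n\{\log\lambda+\kappa(R_n)\}.
\]

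\noindent
\textbf{Assumption (T)} For some sequence $R_n\ge1$, we have
$n\,G_0(|\theta|>R_n)\to0$ and $E_n=o(\lambda^2)$.

\begin{remark}\label{rem:ex}
If $h$ is a Student density, or a normal density with a normal prior on its mean
and an inverse gamma prior on its variance, one can take $\kappa(R)=C\log(2R)$.
Then \textbf{(T)} holds as soon as $G_0(|\theta|>x)\le Ce^{-cx^r}$ for some
$r>2/3$. This includes the Laplace, gamma and logistic laws, and all log-concave
laws. If $h$ is a fixed normal density, one can take $\kappa(R)=CR^2$. Then
\textbf{(T)} holds when $x^{-2}\log G_0(|\theta|>x)\to-\infty$.
\end{remark}

For uniform statements we fix $0<v_-<v_+$. We denote by $\mathcal P(R)$ the set of
pairs $(G_0,v_0)$ with $G_0([-R,R])=1$ and $v_-\le v_0\le v_+$. The prior does not
depend on $R$, $v_-$ or $v_+$.

\subsection*{Roadmap}

Section~\ref{sec:cons} contains the consistency results and
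Section~\ref{sec:rates} the rates. The bounds on the marginal likelihood behind
them are stated in Section~\ref{sec:aux}. Section~\ref{sec:proofs} gives the
proofs, except for two technical lemmas which are proved in the appendix.

\section{Consistency without identifiability}\label{sec:cons}

We first exclude the variances which are too small. For
$0<\tau\le\tau_*=\min(v_-/2,1/e)$, define
\[
\Gamma_n(\tau)=\frac{\lambda^2\rho_n(\tau)}{\log^3(1/\tau)},\qquad
\rho_n(\tau)=\min\Big\{1,\frac{\tau\lambda}{\min(R_n^2,\lambda)}\Big\}.
\]
Note that $\tau\le\rho_n(\tau)\le1$.

\begin{theorem}\label{th:under}
There is a constant $M$, depending only on the prior and on $v_-,v_+$, with the
following property. If $R_n\ge1$ and $0<\tau_n\le\tau_*$ satisfy
$\Gamma_n(\tau_n)\ge ME_n$ for all large $n$, then
\[
\sup_{(G_0,v_0)\in\mathcal P(R_n)}\esp_0\,\Pi_n(v\le v_0-\tau_n)\longrightarrow0 .
\]
\end{theorem}

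When $G_0$ has no Gaussian component, variances which are too large are excluded
by the data. This leads to our main result.

\begin{theorem}\label{th:cons}
Suppose that $G_0$ has no Gaussian component and satisfies \textbf{(T)}. Then, for
every $v_0>0$ and every $\epsilon>0$,
\[
\esp_0\,\Pi_n\big(|v-v_0|+d(G,G_0)>\epsilon\big)\longrightarrow0 .
\]
\end{theorem}

If $G_0=G'*N(0,s)$, where $G'$ has no Gaussian component, then
$G'(|\theta|>x)\le2G_0(|\theta|>x)$ and the theorem applies to $(G',v_0+s)$. Under
\textbf{(T)}, the posterior of $v$ thus always concentrates at the variance of the
largest Gaussian component of $f_0$. Note also that the Bayes rule
$\int\theta\varphi_v(y-\theta)\,dG(\theta)/f_{G,v}(y)$ is continuous in $(G,v)$.
In the setting of Theorem~\ref{th:cons}, its posterior therefore concentrates at
$\esp_0(X_1\mid Y_1=y)$ for each $y$.

\begin{remark}
Some condition relating the tails of $G_0$ and $h$ is necessary. Let $G_0$ be
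Cauchy, let $h=\varphi_1$, and let $v$ be inverse gamma. Then $Y_*=\max_j|Y_j|$ is
of exact order $n$ in probability. Since the prior mean of $f_{G,v}$ given $v$ is
$\varphi_{1+v}$, a compact set of variances contributes at most
$C^ne^{-cY_*^2}$ to the marginal likelihood. The set
$\{Y_*^2\le v\le2Y_*^2,\ G([-1,1])\ge1/2\}$ contributes at least $(c/Y_*)^{n+C}$.
Hence the posterior of $v$ leaves every compact subset of $(0,\infty)$. We do not
claim that \textbf{(T)} is the weakest sufficient condition. In particular, it
does not cover a fixed normal base measure combined with a signal whose tails are
exactly of Gaussian order.
\end{remark}

\section{Adaptive rates of convergence}\label{sec:rates}

\subsection{Bounded signals}

Put $r_n=\log\log n/\log n$.

\begin{theorem}\label{th:rate}
For each fixed $R\ge1$ there is a constant $C$ such that, uniformly over
$\mathcal P(R)$,
\[
\esp_0\,\Pi_n\Big(-C\frac{(\log\log n)^4}{(\log n)^2}\le v-v_0\le Cr_n,\ \
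d(G,G_0)\le C\sqrt{r_n}\Big)\longrightarrow1 .
\]
The rates $r_n$ and $\sqrt{r_n}$ are minimax. More precisely, there is $c>0$ such
that, for all estimators $\hat v_n$ and $\hat G_n$,
\[
\liminf_n\sup_{\mathcal P(R)}\pr_0(|\hat v_n-v_0|\ge cr_n)\ge\tfrac12,\qquad
\liminf_n\sup_{\mathcal P(R)}\pr_0\big(d(\hat G_n,G_0)\ge c\sqrt{r_n}\big)\ge\tfrac12 .
\]
\end{theorem}

The lower bound for the variance is due to Kotekal \cite{Kot}. We recall a
moment-matching argument, in the manner of \cite{WY,Kot}, because it gives the
bound for $G_0$ at the same time. Observe that our bound on $v-v_0$ is much
tighter from below than from above, although identifiability fails only from
below.

\subsection{Signals with a Fourier envelope}

Rates are also available for unbounded signals.

\begin{corollary}\label{cor:env}
Suppose that $\kappa(R)\le C\log(2R)$ and $G_0(|\theta|>x)\le Ce^{-cx^2}$. Suppose
also that $|\Phi_{G_0}(u)|\ge ce^{-a|u|^r}$ for large $|u|$, where $a>0$ and
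$0<r<2$. Then, for some $C'$,
\[
\esp_0\,\Pi_n\big(|v-v_0|>C'(\log n)^{r/2-1}\big)\longrightarrow0 .
\]
\end{corollary}

This is the rate obtained in \cite{BM} under such an envelope. The posterior
reaches it without using $a$ or $r$.

\section{Auxiliary result: marginal likelihood and non-colliding paths}
\label{sec:aux}

In this section $R=R_n$, $(G_0,v_0)\in\mathcal P(R)$ and $E_n\le\lambda^2$, so that
$R\le\lambda^{3/2}$. All statements hold for large $n$, uniformly in $(G_0,v_0)$.
The letters $c,C$ stand for positive constants which depend only on the prior and
on $v_-,v_+$, and which may differ between occurrences.

Let $B=\lceil R+A_0\sqrt\lambda\,\rceil\le\lambda^2$. The constant $A_0\ge1$ is
chosen so large that, for $v_-/2\le v\le v_+$, both the supremum and the integral
of $\varphi_v$ over $\{|x|\ge B-R-2\}$ are at most $n^{-10}$. Put
\[
D=\lceil\lambda\rceil,\qquad\eta=D^{-20},\qquad
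\cY=\eta\mathbb Z\cap[-B,B],\qquad\cY^+=\cY\cup\{B+\eta\}.
\]
The grid $\cY^+$ has $m\le\lambda^{23}$ points. The statistical accuracy at $y$ is
measured by
\[
\omega(y)=\{f_0(y)/n\}^{1/2}+1/n,\qquad 1/n\le\omega(y)\le Cn^{-1/2}.
\]
Since $|(\log f_0)'(y)|\le(|y|+R)/v_0$, the functions $\log f_0$ and $\log\omega$
are $C\lambda^2$-Lipschitz on $[-B-2,B+2]$.

For $0<t\le v_-/2$ and $S=\{y_1<\dots<y_k\}\subset\cY$, define
\begin{equation}\label{Xi}
V_t(S)=\int_{\theta_1<\dots<\theta_k}
\det\Big[\frac{\varphi_{v_0-t}(y_i-\theta_j)}{\omega(y_i)}\Big]_{i,j\le k}
\prod_{j=1}^kdG_t(\theta_j),\qquad
\Xi(t)=\sum_{S\subset\cY}V_t(S),
\end{equation}
with $V_t(\emptyset)=1$. The determinants are positive. We shall see that $\Xi(t)$
is a weighted count of families of Brownian paths which do not meet after time
$t$.

Let $\cL_n(G,v)=\prod_j(f_{G,v}/f_0)(Y_j)$ and $t_0=\lambda^{-2}$. The first
proposition bounds the denominator of the posterior.

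\begin{proposition}\label{prop:low}
With $\pr_0$-probability tending to one,
$\int\cL_n\,d\Pi\ge e^{-CE_n}/\Xi(t_0)$.
\end{proposition}

Let $\cA$ be the set of pairs $(G,v)$ such that
\begin{itemize}
\item[(a)] $\|F_{G,v}-F_0\|_\infty\le2\lambda^2n^{-1/2}$;
\item[(b)] the $J=\lceil\lambda^5\rceil$ largest atoms of $G$ have total mass at
least $1-n^{-2}$;
\item[(c)] $v\ge\lambda^{-11}$, and $|f_{G,v}(y)-f_0(y)|\le\lambda^{12}\omega(y)$
for all $y\in\cY^+$.
\end{itemize}
The next two propositions deal with the numerator.

\begin{proposition}\label{prop:loc}
We have $\esp_0\Pi_n(\cA^c)\to0$.
\end{proposition}

\begin{proposition}\label{prop:up}
For $0<\tau\le\tau_*$, we have
$\Pi(\cA\cap\{v\le v_0-\tau\})\le e^{CE_n}/\Xi(\tau)$.
\end{proposition}

It remains to compare the two values of $\Xi$.

\begin{proposition}\label{prop:gain}
There is a constant $M_0$ such that, if $0<\tau\le\tau_*$ and
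$\Gamma_n(\tau)\ge M_0\lambda$, then $\Xi(t_0)\le e^{-c\Gamma_n(\tau)}\,\Xi(\tau)$.
\end{proposition}

\section{Proofs}\label{sec:proofs}

We rely on four classical facts.

\medskip\noindent\textbf{(F1)}
A non-trivial linear combination of $k$ distinct translates of $\varphi_v$ has at
most $k-1$ real zeros, counted with multiplicity \cite{Kar}.

\medskip\noindent\textbf{(F2)}
A polynomial $P$ of degree at most $D$ satisfies
$\sup_{[0,1]}|P'|\le2D^2\sup_{[0,1]}|P|$ (A.~A.~Markov).

\medskip\noindent\textbf{(F3)}
Let $x_1<\dots<x_p$ and $x_1'<\dots<x_p'$, and let $\Delta$ denote the Vandermonde
product. The probability that independent Brownian bridges of duration $s$, from
$x_i$ to $x_i'$, do not meet equals
\begin{equation}\label{KM}
\frac{\det[\varphi_s(x_i'-x_j)]}{\prod_i\varphi_s(x_i'-x_i)}
=\frac{\Delta(x)\Delta(x')}{s^{p(p-1)/2}\prod_{l<p}l!}\;I,\qquad
e^{-p(x_p-x_1)(x_p'-x_1')/s}\le I\le1 .
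\end{equation}
The left side is the Karlin--McGregor formula \cite{KM}. The identity is the
Harish-Chandra--Itzykson--Zuber formula \cite{HC,IZ}, in which $I$ is the average
over Haar unitary matrices $U$ of
$\exp\{(\sum_{i,j}|U_{ij}|^2x_ix_j'-\sum_ix_ix_i')/s\}$. The upper bound on $I$ is
the rearrangement inequality. The lower bound follows after translating so that
$x_1=x_1'=0$. We also note that $l!\ge(l/e)^l$ and Jensen's inequality give
\begin{equation}\label{fact}
\textstyle\prod_{l<p}l!\ge(p/2e)^{p(p-1)/2}.
\end{equation}

\medskip\noindent\textbf{(F4)}
Given $h$, we may write $G=\gamma/\gamma(\R)$ with
$\gamma=\sum w\,\delta_\theta$, where the pairs $(\theta,w)$ form a Poisson process
$\xi$ of intensity $d\nu=\alpha h(\theta)\,d\theta\,e^{-w}dw/w$. The mass
$\gamma(\R)$ has the gamma law of shape $\alpha$ and is independent of $G$
\cite{Fer}. For $H\ge0$, the Mecke formula \cite[Chapter~4]{LP} states that
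\[
\esp\sum_{x_1,\dots,x_K\in\xi\text{ distinct}}H(x,\xi)
=\int\esp\,H(x,\xi\cup\{x_1,\dots,x_K\})\,d\nu^{\otimes K}(x).
\]

We also need two lemmas, whose proofs are in the appendix.

\begin{lemma}\label{lem:app}
Let $v_-/2\le v\le v_+$.
\begin{itemize}
\item[(i)] On any interval of length at most one, $\varphi_v$ is within $n^{-10}$
of a polynomial of degree at most $D$.
\item[(ii)] There is a space $\cT$ of functions, containing the constants and of
dimension $N\le CN_n$, such that each $\varphi_v(y-\cdot)$ with $|y|\le B$ is
within $n^{-9}$ of an element of $\cT$, uniformly on $[-B,B]$.
\end{itemize}
\end{lemma}

Put $a_v(\theta)=(\varphi_v(y-\theta)/\omega(y))_{y\in\cY^+}$. For
$1\le k\le|\cY|$ and $0<t\le v_-/2$, let
\[
b_k(t)=\max_{S\subset\cY,\ |S|=k}\ \min\Big\{\int|\langle\mathbf c,
a_{v_0-t}(\theta)\rangle|\,dG_t(\theta):\ \operatorname{supp}\mathbf c\subset S,\
\|\mathbf c\|_\infty=1\Big\}.
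\]

\begin{lemma}\label{lem:b}
The sequence $b_k(t)$ is non-increasing, $b_1(t)\le C\sqrt n$, and
$b_k(t)\le n^{-7}$ for $k>N$. For every $L\ge1$,
\[
\Xi(t)\le(m+1)(mL)^N\prod_k\max\{1,b_k(t)/L\}.
\]
In particular, $\Xi(t)\le e^{C\lambda^3}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:under}]
Take $M\ge\max(1,M_0)$. Since $E_n\ge\lambda$ and $\Gamma_n\le\lambda^2$, all four
propositions apply. Let $\Omega_1$ be the event of Proposition~\ref{prop:low}. As
$\esp_0\cL_n=1$,
\[
\esp_0\big[1_{\Omega_1}\Pi_n(\cA\cap\{v\le v_0-\tau_n\})\big]
\le e^{CE_n}\,\frac{\Xi(t_0)}{\Xi(\tau_n)}\le e^{CE_n-c\Gamma_n(\tau_n)}.
\]
This tends to zero if $M$ is large. So do $\pr_0(\Omega_1^c)$ and
$\esp_0\Pi_n(\cA^c)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:low}]
As in \cite{GvdV}, we approximate the mixing distribution by a discrete one with
the same moments. Here, however, the locations range over a large set, and the
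weights are constrained only in the directions which the data can see.

Put $v_*=v_0-t_0$ and $R'=\lceil R\rceil+1$. The law $G_{t_0}$ has mass at most
$2e^{-\lambda^2/2}$ outside $[-R',R']$. On this interval, the logarithm of its
density is $\lambda^4$-Lipschitz. Cut the interval into blocks of length $D^{-4}$,
on each of which the density varies by a factor at most $e$. Cut each block into
$D^5$ equal cells. There are at most $\lambda^{11}$ cells $I_i$, and we put
$p_i=G_{t_0}(I_i)$.

\emph{Step 1: quadrature with arbitrary nodes.}
Fix any points $\theta_i\in I_i$. We claim that there are weights $w_i\ge0$ such
that, on each block, $\sum w_i\delta_{\theta_i}$ and $G_{t_0}$ have the same
moments of orders $0,\dots,D$.

If not, Farkas' lemma gives a block and a polynomial $P$ of degree at most $D$
which is non-negative at the nodes of the block and has negative
$G_{t_0}$-integral over it. Rescale the block to $[0,1]$ and normalize so that
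$\sup|P|=1$. By (F2), $P\ge-2D^{-3}$ on $[0,1]$. Hence $\max P=1$, and $P\ge1/2$ on
an interval of length $1/(4D^2)$. The mean of $P$ over the block is then at least
$1/(8eD^2)-2D^{-3}>0$, a contradiction.

Each $w_i$ is at most the mass of its block, so
$\sum w_i/p_i\le eD^5\lambda^{11}\le\lambda^{17}$. By Carath\'eodory's theorem for
cones, we can change the weights so that at most $N+1$ are non-zero, while
preserving $\sum w_i/p_i$ and $\sum w_i\psi(\theta_i)$ for all $\psi\in\cT$. Then
discard the weights below $2n^{-6}$, and call $T$ the set of remaining indices. We
have $|T|\le N+1$ and $w_i\le\lambda^{17}p_i$. By Lemma~\ref{lem:app} and
\eqref{ridge},
\begin{equation}\label{quad}
\min_{i\in T}w_i\ge2n^{-6},\qquad
\Big|\sum_{i\in T}w_i-1\Big|\le n^{-5},\qquad
\sup_{|y|\le B}\Big|\sum_{i\in T}w_i\varphi_{v_*}(y-\theta_i)-f_0(y)\Big|\le n^{-5}.
\end{equation}

\emph{Step 2: volume of the good configurations.}
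Now draw the $\theta_i$ independently from $G_{t_0}(\cdot\mid I_i)$. Consider the
matrix with columns $p_ia_{v_*}(\theta_i)$ and rows restricted to $\cY$. Let
$\Sigma$ be the sum of the absolute values of all its minors, the empty one
included. Products of distinct cells, taken in increasing order, are disjoint
subsets of the domain of integration in \eqref{Xi}. Hence $\esp\Sigma\le\Xi(t_0)$,
and $\Sigma\le2\Xi(t_0)$ with probability at least $1/2$.

Let $W$ have columns $w_ia_{v_*}(\theta_i)$, $i\in T$, and the same rows. Since
$\det(\mathrm{Id}+W^\top W)$ is the sum of the squared minors of $W$, on this event
\begin{equation}\label{detW}
\det(\mathrm{Id}+W^\top W)^{1/2}\le2\lambda^{17(N+1)}\,\Xi(t_0).
\end{equation}
For $|T|\le N+1$, let $\Theta_T$ be the set of $(\theta_i)_{i\in T}\in\prod_TI_i$
for which some weights satisfy \eqref{quad} and \eqref{detW}. We have shown that
the probabilities of the sets $\Theta_T$ add up to at least $1/2$. There are at
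most $\lambda^{CN}$ sets $T$, and each $\theta_i$ has density at most $eD^9$. We
may therefore fix $T$ such that $\Theta_T$ has Lebesgue measure at least
$\lambda^{-CN}$.

Let $\cU$ be the set of configurations $(\theta_i,w_i(1+s_i))_{i\in T}$ where
$\theta\in\Theta_T$, the weights $w$ satisfy \eqref{quad} and \eqref{detW}, and
\[
\|s\|_2^2+\|Ws\|_2^2\le\lambda^{-12}.
\]
By \eqref{detW}, this ellipsoid has volume at least $\lambda^{-CN}/\Xi(t_0)$. So
$\cU$ has measure at least $\lambda^{-CN}/\Xi(t_0)$ for
$\prod_{i\in T}d\theta_i\,dw_i/w_i$.

\emph{Step 3: prior mass.}
Use (F4), and consider the event $\mathcal E$ on which
\begin{itemize}
\item the points of $\xi$ with $w>n^{-6}$ form a configuration of $\cU$;
\item the other points have total weight at most $2\alpha n^{-6}$;
\item $v_*\le v\le v_*+n^{-6}$.
\end{itemize}
Given $h$, these three conditions are independent. The second has probability at
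least $1/2$ and the third at least $cn^{-6}$. Also $\nu(w>n^{-6})\le C\lambda$. If
$h\ge e^{-\kappa(R)}$ on $[-R',R']$, the first condition therefore has probability
at least $e^{-C\lambda}(\alpha e^{-\kappa(R)})^{|T|}\lambda^{-CN}/\Xi(t_0)$. By
\textbf{(H)}, it follows that $\Pi(\mathcal E)\ge e^{-CE_n}/\Xi(t_0)$.

\emph{Step 4: likelihood.}
On $\mathcal E$, the function $\zeta=\gamma*\varphi_v-f_0$ satisfies
$|\zeta|\le\lambda^{-6}\omega+Cn^{-5}\le2\lambda^{-6}\omega$ on $\cY$. On a
subinterval of $[-B,B]$ of length $D^{-2}$, the function $\omega$ varies by a
bounded factor, and $\zeta$ is within $3n^{-10}$ of a polynomial of degree at most
$D$. Since $\eta=D^{-20}$, (F2) gives $|\zeta|\le C\lambda^{-6}\omega$ on all of
$[-B,B]$. Treating separately the points where $f_0\ge1/n$ and where $f_0<1/n$, we
get on this interval
\[
\big(\sqrt{\gamma*\varphi_v}-\sqrt{f_0}\big)^2\le\min(\zeta^2/f_0,|\zeta|)
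\le C\lambda^{-6}/n .
\]
Both functions have integral at most $2n^{-10}$ outside $[-B,B]$. Normalizing
$\gamma$ at most doubles the $L_2$ distance between the square roots. Thus
$\|\sqrt{f_{G,v}}-\sqrt{f_0}\|_2^2\le C\lambda^{-4}/n$, which implies
$\esp_0|\cL_n-1|\le C\lambda^{-2}$ on $\mathcal E$. By Fubini's theorem and
Markov's inequality, $\int_{\mathcal E}\cL_n\,d\Pi\ge\Pi(\mathcal E)/2$ with
probability tending to one.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:loc}]
Take a real even kernel $\chi$ whose Fourier transform has values in $[0,1]$ and
equals one on $[-1,1]$, and which satisfies $|\chi(x)|\le Ce^{-|x|^{1/2}}$. The
inverse transform of a Gevrey cut-off function has these properties. Let $\psi$
range over the $2m$ functions
\[
x\mapsto\chi(\lambda^7(y-x))_\pm/\|\chi\|_\infty,\qquad y\in\cY^+,
\]
which take values in $[0,1]$. Write $P_n$ for the empirical measure, $F_n$ for its
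distribution function, and $P_0,P_{G,v}$ for the laws of one observation. Let
$\Omega$ be the event that
\[
\|F_n-F_0\|_\infty\le\lambda^2n^{-1/2}\quad\text{and}\quad
\big|\sqrt{P_n\psi}-\sqrt{P_0\psi}\big|\le\lambda^2n^{-1/2}\ \text{ for all }\psi .
\]
For a sample from any law, each of these statistics deviates from its population
value by more than $\lambda^2n^{-1/2}$ with probability at most $2e^{-\lambda^4}$.
This follows from the Dvoretzky--Kiefer--Wolfowitz and Chernoff inequalities.
Hence $\pr_0(\Omega)\to1$.

Suppose that $(G,v)$ satisfies (b) and that
$P_{G,v}^{\otimes n}(\Omega)>2e^{-\lambda^4}$. We show that $(G,v)\in\cA$. The
deviation bound gives (a), and also
$|\sqrt{P_{G,v}\psi}-\sqrt{P_0\psi}|\le2\lambda^2n^{-1/2}$ for all $\psi$. Some
atom of $G$ has mass at least $1/(2J)$, so $F_{G,v}$ increases by at least $1/(4J)$
over an interval of length $2\sqrt v$. As $f_0$ is bounded, (a) forces
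$v\ge c\lambda^{-10}\ge\lambda^{-11}$.

By Fourier inversion, convolution with $\lambda^7\chi(\lambda^7\cdot)$ then changes
$f_{G,v}$ and $f_0$ by at most $n^{-2}$. Splitting the integral at
$|x-y|=\lambda^{-2}$, we see that the two functions $\psi$ attached to $y$ satisfy
$P_0\psi\le C(f_0(y)+1/n)$. Therefore $|P_{G,v}\psi-P_0\psi|\le C\lambda^4\omega(y)$
and $|f_{G,v}(y)-f_0(y)|\le C\lambda^{11}\omega(y)$. This proves (c).

By the stick-breaking representation \cite{Set}, (b) fails with prior probability
at most $n^2\{\alpha/(1+\alpha)\}^J\le e^{-\lambda^4}$. Consequently
\[
\esp_0\Big[1_\Omega\int_{\cA^c}\cL_n\,d\Pi\Big]
=\int_{\cA^c}P_{G,v}^{\otimes n}(\Omega)\,d\Pi\le3e^{-\lambda^4}.
\]
This suffices, because Proposition~\ref{prop:low} and Lemma~\ref{lem:b} give
$\int\cL_n\,d\Pi\ge e^{-C\lambda^3}$ with probability tending to one.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:up}]
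Write $b_k=b_k(\tau)$. Let $K\le N$ be the number of indices $j$ with
$b_{2j-1}\ge\lambda^{40}$, and put $Q=\prod_{j\le K}b_{2j-1}^2$.
Lemma~\ref{lem:b} with $L=\lambda^{40}$ gives $\Xi(\tau)\le\lambda^{CN}Q$. It is
thus enough to prove, for each fixed $v\in[\lambda^{-11},v_0-\tau]$, that
\begin{equation}\label{goal}
\Pi(G:(G,v)\in\cA)\le Cn\lambda^{CK}/Q .
\end{equation}
We may assume that $K\ge1$.

Let $\mathcal E$ be the event that $(G,v)\in\cA$ and $|\gamma(\R)-1|\le1/n$. By
(F4), the left side of \eqref{goal} is at most $Cn\,\Pi(\mathcal E)$. On
$\mathcal E$, the $J$ largest atoms of $\gamma$ carry all its mass except at most
$2n^{-2}$, and
\begin{equation}\label{box}
\Big\|\int a_v\,d\gamma-\int a_v\,dG_{v_0-v}\Big\|_\infty\le3\lambda^{12}.
\end{equation}
Indeed, by \eqref{ridge}, the second integral has coordinates $f_0(y)/\omega(y)$.

\emph{Step 1: selection of $K$ atoms.}
On $\mathcal E$ we select atoms $(\theta_j,w_j)$ of $\gamma$ one after the other.
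Suppose that distinct $\theta_1,\dots,\theta_{j-1}$ have been selected, with
$j\le K$. Take a set of $2j-1$ grid points which attains the maximum defining
$b_{2j-1}$. There is a vector $\mathbf c_j$ supported on this set, with
$\|\mathbf c_j\|_\infty=1$, such that $u_j=\langle\mathbf c_j,a_v\rangle$ and its
derivative vanish at $\theta_1,\dots,\theta_{j-1}$. By (F1), these zeros are
exactly double and there are no others. We may therefore assume that $u_j\ge0$.

Since $u_j*\varphi_{v_0-\tau-v}=\langle\mathbf c_j,a_{v_0-\tau}\rangle$, where
$\varphi_0$ means $\delta_0$, we get
\[
\int u_j\,dG_{v_0-v}=\int|\langle\mathbf c_j,a_{v_0-\tau}\rangle|\,dG_\tau
\ge b_{2j-1}.
\]
By \eqref{box}, $\int u_j\,d\gamma\ge b_{2j-1}-3m\lambda^{12}\ge b_{2j-1}/2$. As
$u_j\le mn\lambda^6$, the atoms other than the $J$ largest contribute at most one
to this integral. Hence some atom satisfies
\begin{equation}\label{atom}
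w_ju_j(\theta_j)\ge b_{2j-1}/(4J).
\end{equation}
It differs from the previous ones, where $u_j$ vanishes. Moreover,
$u_j(\theta_j)\ge1$, which forces $|\theta_j|\le B+C\sqrt\lambda$.

\emph{Step 2: a large Jacobian.}
Put $\tilde u_j(\theta)=(e^{\eta(\theta-\theta_j)/v}-1)u_j(\theta)$. We have
\[
e^{\eta(\theta-\theta_j)/v}\varphi_v(y-\theta)
=e^{\{2\eta(y-\theta_j)+\eta^2\}/(2v)}\,\varphi_v(y+\eta-\theta),
\]
and $\eta B/v\to0$. So $\tilde u_j=\langle\tilde{\mathbf c}_j,a_v\rangle$ for some
$\tilde{\mathbf c}_j\in\R^{\cY^+}$ with $\|\tilde{\mathbf c}_j\|_\infty\le C$.

Consider the map
\[
\Psi:(\log w_1,\theta_1,\dots,\log w_K,\theta_K)\longmapsto
\sum_{j\le K}w_ja_v(\theta_j)\in\R^{\cY^+}.
\]
Take its Jacobian matrix at the selected atoms, and multiply it on the left by the
matrix with rows
$\mathbf c_1,\tilde{\mathbf c}_1,\dots,\mathbf c_K,\tilde{\mathbf c}_K$. The
functions $u_j$ and $\tilde u_j$ vanish to second order at $\theta_i$ for $i<j$,
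and $\tilde u_j(\theta_j)=0$. The product is therefore triangular, with diagonal
entries $w_ju_j(\theta_j)$ and $(\eta/v)w_ju_j(\theta_j)$. By \eqref{atom}, its
determinant is at least $\lambda^{-CK}Q$.

Expand this determinant by the Cauchy--Binet formula. There are at most $m^{2K}$
terms, and each minor of the left factor is at most $(2K)!\,C^{2K}\le\lambda^{CK}$
in absolute value. Hence there is $S\subset\cY^+$ with $|S|=2K$ such that the
corresponding coordinates $\Psi_S$ of $\Psi$ satisfy
\begin{equation}\label{jac}
|\operatorname{Jac}\Psi_S|\ge Q':=\lambda^{-CK}Q
\end{equation}
at the selected atoms.

\emph{Step 3: integration.}
Fix $S$. By (F1), $\Psi_S$ determines the measure $\sum w_j\delta_{\theta_j}$, so
it is at most $K!$-to-one where the $\theta_j$ are distinct. Apply the Mecke
formula to the number of $K$-tuples of atoms which satisfy \eqref{jac}, multiplied
by the indicator of \eqref{box}. For fixed $\xi$, condition \eqref{box} for the
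augmented process confines $\Psi_S$ to a cube of side $6\lambda^{12}$. In the
coordinates $(\log w,\theta)$, the intensity $\nu$ has density at most
$\alpha\|h\|_\infty$. By a change of variables, the expectation given $h$ is at
most
\[
(\alpha\|h\|_\infty)^K\,K!\,(6\lambda^{12})^{2K}/Q' .
\]
Summing over $S$ and using \textbf{(H)}, we obtain
$\Pi(\mathcal E)\le\lambda^{CK}/Q$. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gain}]
Write $\Gamma=\Gamma_n(\tau)$ and $\rho=\rho_n(\tau)$. Since
$\Gamma\le\tau\lambda^3$, the choice $M_0\ge2$ ensures that $\tau\ge2t_0$.

\emph{Step 1: paths.}
For $y\in\cY$, let $\beta_y$ be a Brownian motion on $[0,v_0]$ with initial law
$G_0$, conditioned to end at $y$. Take these paths independent. The position
$\beta_y(t)$ has law $\varphi_{v_0-t}(y-\theta)\,dG_t(\theta)/f_0(y)$. Put
$z_y=f_0(y)/\omega(y)\le C\sqrt n$. By (F3),
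\begin{equation}\label{paths}
V_t(S)=\prod_{y\in S}z_y\cdot
\pr\big(\text{the paths }\beta_y,\ y\in S,\text{ do not meet during }[t,v_0]\big).
\end{equation}

Call a path $\beta$ \emph{tame} if
\[
\sup_{s\le v_0}|\beta(s)-\beta(0)|\le A\sqrt\lambda\qquad\text{and}\qquad
\sup_{s\le\tau}|\beta(s)-\beta(0)|\le A\sqrt{\tau\lambda}.
\]
For a large constant $A\ge1$,
\[
z_y\,\pr(\beta_y\text{ is not tame})\le n\int\varphi_{v_0}(y-x)\,
\pr(\text{the bridge from $x$ to $y$ is not tame})\,dG_0(x)\le1/n .
\]
Indeed, the first factor of the integrand is at most $n^{-2}$ unless
$|y-x|\le C\sqrt\lambda$. In the latter case the second factor is at most $n^{-2}$,
by the Gaussian maximal inequality.

For $\cY'\subset\cY$, let $\Xi^\circ(t;\cY')$ be the sum of \eqref{paths} over
$S\subset\cY'$, with the added requirement that all paths be tame. Deleting paths
preserves the absence of meetings. Hence
\begin{equation}\label{tame}
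\Xi^\circ(t;\cY')\le\sum_{S\subset\cY'}V_t(S)\le(1+1/n)^m\,\Xi^\circ(t;\cY')
\le2\,\Xi^\circ(t;\cY').
\end{equation}

\emph{Step 2: one window can hold many paths.}
Let $k=\lfloor c_0\lambda/\log(1/\tau)\rfloor$, where $c_0\le1/4$ is a small
constant. Then $k\ge\sqrt\lambda$ for large $n$. Choose $x_0\in[-R,R]$ with
$G_0([x_0,x_0+\sqrt\tau])\ge\sqrt\tau/(3R)\ge\lambda^{-3}$. Choose a set
$S_0\subset\cY\cap[x_0,x_0+2\sqrt k]$ of $k$ points $y_i$ with gaps at least
$k^{-1/2}$.

In the integral defining $V_\tau(S_0)$, restrict $\theta_j$ to
$x_0+\sqrt{\tau/k}\,[2j-1,2j]$. Each of these intervals has $G_\tau$-mass at least
$\lambda^{-3}(2\pi k)^{-1/2}e^{-2k}\ge e^{-3k}$. All the $y_i$ and $\theta_j$ lie
in an interval of length $2\sqrt k$, and
\[
\Delta(y)\Delta(\theta)\ge(\sqrt\tau/k)^{k(k-1)/2}\Big(\prod_{l<k}l!\Big)^2 .
\]
By \eqref{KM} and \eqref{fact},
$\det[\varphi_{v_0-\tau}(y_i-\theta_j)]\ge e^{-Ck^2}\tau^{k^2/4}$. As
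$\omega\le Cn^{-1/2}$, we get, for $c_0$ small enough,
\[
V_\tau(S_0)\ge\exp\{k\lambda/2-Ck^2\log(1/\tau)\}\ge e^{k\lambda/4}.
\]

Let $\cN=\{y\in\cY:|y-x_0|\le5A\sqrt\lambda\}$. A tame path stays within
$2A\sqrt\lambda$ of its end point. So a tame path ending in $S_0$ never meets a
tame path ending outside $\cN$. By independence and \eqref{tame},
\begin{equation}\label{insert}
\Xi(\tau)\ge\Xi^\circ(\tau;S_0)\,\Xi^\circ(\tau;\cY\setminus\cN)
\ge\tfrac12e^{k\lambda/4}\,\Xi^\circ(\tau;\cY\setminus\cN).
\end{equation}

We now put $q=\lfloor k/8\rfloor$ and split the sum defining $\Xi^\circ(t_0;\cY)$
according to the size of $S\cap\cN$.

\emph{Step 3: sets with $|S\cap\cN|<q$.}
Delete the paths which end in $\cN$, and ignore meetings before time $\tau$. By
\eqref{insert}, these sets contribute at most
\[
\sum_{j<q}(Cm\sqrt n)^j\;\Xi^\circ(\tau;\cY\setminus\cN)
\le n^q\,\Xi^\circ(\tau;\cY\setminus\cN)\le2e^{-k\lambda/8}\,\Xi(\tau).
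\]

\emph{Step 4: sets with $|S\cap\cN|\ge q$.}
Fix $q$ points of $S\cap\cN$. If their paths are tame, then at times $t_0$ and
$\tau$ they lie in
\[
[x_0-7A\sqrt\lambda,\,x_0+7A\sqrt\lambda]\cap
[-R-A\sqrt{\tau\lambda},\,R+A\sqrt{\tau\lambda}].
\]
The length $\ell$ of this interval satisfies
$\ell^2\le C\{\min(R^2,\lambda)+\tau\lambda\}\le C\tau\lambda/\rho$.

Condition on all positions at time $t_0$ and on all paths after time $\tau$.
Suppose that the $q$ paths lie in the above interval at both times. In between,
they are independent bridges of duration $\tau-t_0\ge\tau/2$. They must meet unless
they are in the same order at both times, so we assume that they are.

Let $p=\lfloor c_1\rho q^2/\lambda\rfloor\le q$, where $c_1\le1$ is a small
constant. Since $\rho q^3/\lambda\ge c\Gamma$ and $q\le\lambda$, we have $p\ge2$
and $pq\ge c\Gamma$ once $M_0$ is large enough in terms of $c_1$. Form
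$g=\lfloor q/p\rfloor\ge q/(2p)$ disjoint groups of $p$ consecutive paths. At each
of the two times, the ranges of the groups add up to at most $\ell$. So at least
$g/2$ groups have both ranges at most $4\ell/g\le8\ell p/q$. By \eqref{KM} and
\eqref{fact}, the paths of such a group avoid each other with probability at most
\[
\Big(\frac{256\,e\,\ell^2p}{\tau q^2}\Big)^{p(p-1)/2}\le e^{-p(p-1)/2},
\]
provided that $c_1$ is small enough.

The groups are independent, so the conditional probability of no meeting during
$[t_0,\tau]$ is at most $e^{-pq/16}$. By \eqref{paths}, the set $S$ contributes at
most $e^{-pq/16}V_\tau(S)$.

Steps 3 and 4 and \eqref{tame} give
$\Xi(t_0)\le(4e^{-k\lambda/8}+2e^{-pq/16})\,\Xi(\tau)$. Both $k\lambda$ and $pq$
are at least $c\Gamma$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cons}]
Choose $v_-<v_0<v_+$. Conditioning $G_0$ on $[-R_n,R_n]$ changes the law of the
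sample by $o(1)$ in total variation, and changes $F_0$ by $o(1/n)$. For fixed
$\tau\le\tau_*$ we have $\Gamma_n(\tau)\ge\tau\lambda^2/\log^3(1/\tau)$, while
$E_n=o(\lambda^2)$. Theorem~\ref{th:under} and Proposition~\ref{prop:loc} then give
\[
\esp_0\,\Pi_n\big(v>v_0-\tau,\ \|F_{G,v}-F_0\|_\infty\le\tau\big)\longrightarrow1 .
\]

It remains to check that, for small $\tau$, this set is contained in
$\{|v-v_0|+d(G,G_0)\le\epsilon\}$. Consider any sequence $(G^{(j)},v^{(j)})$ with
$\liminf v^{(j)}\ge v_0$ and $F_{G^{(j)},v^{(j)}}\to F_0$. The $v^{(j)}$ are
bounded, since $f_{G,v}\le v^{-1/2}$. The $G^{(j)}$ are tight, since the noise is
symmetric. Any limit point $(G,v)$ satisfies $v\ge v_0$ and
$G*N(0,v)=G_0*N(0,v_0)$, hence $G_0=G*N(0,v-v_0)$. As $G_0$ has no Gaussian
component, $(G,v)=(G_0,v_0)$. The sequence therefore converges to $(G_0,v_0)$,
which proves the inclusion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rate} (Upper bound)]
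Here the constants may also depend on $R$. We have $E_n\le C\lambda\log\lambda$.
For $\tau_n=M'\lambda^{-2}\log^4\lambda$ we have
$\Gamma_n(\tau_n)\ge cM'\lambda\log\lambda$. With $M'$ large,
Theorem~\ref{th:under} gives the lower bound on $v-v_0$. By
Proposition~\ref{prop:loc}, we may also assume that (a) holds.

Put $U=\{\lambda/(4v_+)\}^{1/2}$. Integration by parts on $[-B,B]$ shows that the
Fourier transforms of $f_{G,v}$ and $f_0$ differ at $u$ by at most
$C(1+B|u|)\lambda^2n^{-1/2}$. Since $e^{v_0U^2/2}\le n^{1/8}$,
\begin{equation}\label{cf}
\sup_{|u|\le U}\big|\Phi_G(u)e^{-(v-v_0)u^2/2}-\Phi_{G_0}(u)\big|\le n^{-1/3}.
\end{equation}

Suppose that $\delta=\min(v-v_0,1)>0$. Let $k=\lfloor\lambda/(4\log\lambda)\rfloor$
and $\psi(x)=\sin^{2k}(x/\sqrt\lambda)$. This trigonometric polynomial has
frequencies in $[-U,U]$, and the moduli of its coefficients add up to one. By
\eqref{cf},
\[
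\int\psi\,d\{G*N(0,v-v_0)\}\le\int\psi\,dG_0+n^{-1/3}\le2(R^2/\lambda)^k .
\]
On the other hand, let $Z$ be standard normal and $x\in\R$. With probability at
least $e^{-3k}$, we have $\sqrt k\le|Z|\le2\sqrt k$ and $Z$ points away from the
zero of $\psi$ nearest to $x$. In that case
$\psi(x+\sqrt\delta Z)\ge\{\delta k/(4\lambda)\}^k$. Since $G*N(0,v-v_0)$ is a
mixture of the laws $N(x,\delta)$, it follows that
$\{\delta k/(4e^3)\}^k\le2R^{2k}$. Thus $\delta\le C/k$ and $v-v_0\le Cr_n$.

Finally, let $\varepsilon$ be an integrable variable whose characteristic function
vanishes outside $[-1,1]$. Convolve both $G*N(0,(v-v_0)_+)$ and
$G_0*N(0,(v_0-v)_+)$ with the law of $\varepsilon/U$. The resulting laws are within
$C\sqrt{r_n}$ of $G$ and $G_0$ respectively, for the distance $d$. By \eqref{cf},
their densities differ by at most $Un^{-1/3}$. The second law has mass at most
$C/\lambda$ outside $[-\lambda,\lambda]$, so their total variation distance is at
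most $C/\lambda$. Hence $d(G,G_0)\le C\sqrt{r_n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rate} (Lower bound)]
Let $k=\lceil3\lambda/\log\lambda\rceil$ and $t=R^2/(4k)$. The $k$-point Gauss
quadrature $G'$ of $N(0,t)$ is supported on $[-R,R]$. Its moments $m_l(G')$ agree
with those of $N(0,t)$ for $l<2k$. For large $n$, both $(G',v_-)$ and
$(\delta_0,v_-+t)$ belong to $\mathcal P(R)$. By the Cauchy--Schwarz inequality and
the Hermite expansion,
\[
\|f_{G',v_-}-f_{\delta_0,v_-+t}\|_1^2
\le\sum_{l\ge2k}\frac{\{m_l(G')-m_l(N(0,t))\}^2}{l!\,v_-^l}
\le(C/k)^{2k}=o(n^{-2}).
\]
The total variation distance between the two samples thus tends to zero. The
variances differ by $t\ge cr_n$. Since $m_2(G')=t$ and $m_4(G')=3t^2$, the
Paley--Zygmund inequality gives
$d(G',\delta_0)\ge\int\min(|x|,1)\,dG'\ge c\sqrt t$. Le Cam's two-point argument
completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:env}]
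Condition $G_0$ on $[-R_n,R_n]$ with $R_n=C\sqrt\lambda$, as in the proof of
Theorem~\ref{th:cons}. Then $E_n\le C\lambda\log\lambda$, and
Theorem~\ref{th:under} applies with
$\tau_n=M'\lambda^{-1}\log^4\lambda=o(\lambda^{r/2-1})$.

For the other side we compare the Fourier transform with its envelope at a single
large frequency, as is done in \cite{BM,BMP}. Inequality \eqref{cf} follows from
(a) as before, and the conditioning changes $\Phi_{G_0}$ by $o(1/n)$. Hence
\[
e^{-(v-v_0)U^2/2}\ge|\Phi_{G_0}(U)|-2n^{-1/3}\ge(c/2)e^{-aU^r},
\]
so that $v-v_0\le C'\lambda^{r/2-1}$.
\end{proof}

\appendix
\section{Technical proofs}

\begin{proof}[Proof of Lemma~\ref{lem:app}]
Fourier inversion gives $\|\varphi_v^{(k)}\|_\infty\le C^{k+1}\sqrt{k!}$. On an
interval of length one, the Taylor polynomial of degree $D$ therefore has error at
most $C^{D+2}/\sqrt{(D+1)!}\le n^{-10}$. This proves (i).

For (ii), periodize $\varphi_v$ with period $4B$. On $[-2B,2B]$ this changes it by
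at most $Cn^{-10}$. The Fourier coefficient at the frequency
$u\in(\pi/2B)\mathbb Z$ is $e^{-vu^2/2}/(4B)$. Dropping the frequencies
$|u|>C\sqrt\lambda$ changes the function by at most $n^{-10}$ if $C$ is large. We
take for $\cT$ the real trigonometric polynomials with the remaining frequencies.
This space is translation invariant, and its dimension is at most
$CB\sqrt\lambda\le CN_n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:b}]
We omit $t$ from the notation and write $a=a_{v_0-t}$. Removing a point from $S$
can only increase the minimum in the definition of $b_k$, so the sequence is
non-increasing. Also $b_1=\max_{\cY}f_0/\omega\le C\sqrt n$.

If $|S|>N$, the elements of $\cT$ which approximate $\varphi_{v_0-t}(y-\cdot)$,
$y\in S$, are linearly dependent. Hence some admissible $\mathbf c$ satisfies
$|\langle\mathbf c,a\rangle|\le mn^{-8}$ on $[-B,B]$. Outside this interval
$|\langle\mathbf c,a\rangle|\le Cmn$, and $G_t$ has mass at most $n^{-10}$ there.
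So $b_k\le n^{-7}$ for $k>N$.

Next let $V_k^*=\max_{|S|=k}V(S)$, and let $S$ attain this maximum. Then $k!\,V(S)$
is the integral over $\R^k$ of the absolute value of the determinant in \eqref{Xi}.
Take $\mathbf c$ supported on $S$, and $y\in S$ with
$|\mathbf c_y|=\|\mathbf c\|_\infty=1$. Replacing the row indexed by $y$ with
$(\langle\mathbf c,a(\theta_j)\rangle)_{j\le k}$ does not change the absolute value
of the determinant. Expansion along this row gives
\[
V_k^*\le V(S\setminus\{y\})\int|\langle\mathbf c,a\rangle|\,dG_t .
\]
Minimizing over $\mathbf c$, we get $V_k^*\le b_kV_{k-1}^*$, and thus
$V_k^*\le b_1\cdots b_k$. Therefore
\[
\Xi(t)\le\sum_{k=0}^{|\cY|}\prod_{l\le k}(mb_l)
\le(m+1)\prod_{l\le N}\max(1,mb_l)
\le(m+1)(mL)^N\prod_l\max(1,b_l/L).
\]
The last assertion follows with $L=1$, since $N\le C\lambda^2$.
\end{proof}

\end{document}
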